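# Superquadratic Hamiltonian systems without periodic solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Ambrosetti–Rabinowitz condition does not force a time-periodic Hamiltonian system to have a periodic solution, in any dimension. With two or more degrees of freedom, we construct perturbations of $|z|^\mu$, of only quadratic growth, for which every solution is global and escapes to infinity. We also determine the sharp size of the perturbation: below it, there are always infinitely many periodic solutions. Nonexistence occurs as well for Newton's equation $\ddot q+\nabla V(t,q)=0$ with a strictly convex superquadratic potential, where the Dirichlet and Neumann problems have no solution either. In the plane, finite-time blow-up can destroy all periodic solutions. This answers a question of Cagnetta and Gidoni.

## 1. Introduction

Consider
$$\dot z=J\nabla H(t,z),\qquad z=(x,y)\in\mathbb R^{2n},\qquad J(x,y)=(y,-x),\tag{HS}$$
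where $H$ is smooth and periodic in $t$, with the period normalized to $1$. The classical superquadraticity hypothesis is the Ambrosetti–Rabinowitz condition: for some $\nu>2$,
$$0<\nu H(t,z)\le z\cdot\nabla H(t,z)\qquad\text{for all $t$ and all large }|z|.\tag{AR}$$
Rabinowitz [Ra] proved that autonomous systems satisfying (AR) have periodic solutions, and began the study of the forced case. The basic question is whether (AR) forces a periodic solution, or infinitely many, when $H$ depends on time in a general way.

### Previous results

The known positive answers all require further structure.

- Bahri and Berestycki [BB1] obtained infinitely many periodic solutions for $H=H_0(z)+p(t)\cdot z$, when $H_0$ satisfies (AR) and grows between $|z|^{\alpha+1}$ and $|z|^{\beta+1}$ with $1<\alpha\le\beta<2\alpha+1$. See [PT, Lo2] for extensions. The equation $\ddot q+\nabla V(q)=p(t)$ is treated in [BB2, Lo1]. In these works the time dependence is a lower-order perturbation.
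- For planar systems with globally defined solutions, Boscaggin [Bo] obtained infinitely many periodic solutions from the Poincaré–Birkhoff theorem. Fonda and Sfecci [FS] treated weakly coupled second order systems.
- Building on [Gi], Cagnetta and Gidoni [CG] obtained one periodic solution for planar systems with blow-up. They assume, among other things, that every solution which blows up rotates infinitely often, and they ask whether this assumption can be dropped.

To my knowledge, no system satisfying (AR) and having no periodic solution was known.

### New results

Write $\langle z\rangle=(1+|z|^2)^{1/2}$. For $\mu>2$, fix a smooth function $f$ on $[0,\infty)$ with $f''>0$ and $f(s)=s^{\mu/2}$ for $s\ge1$. Put $F(z)=f(|z|^2)$, so that $F$ is $|z|^\mu$ smoothed near the origin. The letters $c,C$ denote positive constants.

**Theorem A.** *Let $n\ge2$, $\mu>2$ and $\varepsilon>0$. There are smooth $1$-periodic functions $K(t,z)$ and $b(t)\ge0$, with $\int_0^1b<\frac\pi2+\varepsilon$ and*
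$$|K|\le b(t)\langle z\rangle^2,\qquad |\nabla K|\le\varepsilon|z|^{\mu-1}+C,\qquad|\partial_tK|\le C\langle z\rangle^\mu,$$
*such that for $H=F+K$ every solution of (HS) is defined on $\mathbb R$ and $|z(t)|\to\infty$ exponentially as $t\to\pm\infty$.*

For $\varepsilon<\mu-2$ this Hamiltonian satisfies (AR). It also satisfies the usual auxiliary conditions $|\nabla H|\le C\,z\cdot\nabla H$ and $|\partial_tH|\le CH$ at infinity. Nevertheless it has no periodic solution of any period, and no bounded solution.

The same phenomenon occurs for convex mechanical systems.

**Theorem B.** *Let $n\ge2$, and let $\mu>2$ be sufficiently close to $2$. There is a smooth $1$-periodic potential $V(t,q)$ on $\mathbb R\times\mathbb R^n$ with*
$$c\langle q\rangle^\mu\le V\le C\langle q\rangle^\mu,\qquad c\langle q\rangle^{\mu-2}I\le D_q^2V\le C\langle q\rangle^{\mu-2}I,$$
*and $q\cdot\nabla V\ge\frac{\mu+2}2V$ for large $|q|$, which has the following property. Every solution of $\ddot q+\nabla V(t,q)=0$ is defined on $\mathbb R$, and its angular momentum $\Lambda=q_1\dot q_2-q_2\dot q_1$ satisfies*
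$$\Lambda(k+1)-\Lambda(k)\ge c\,(1+|\Lambda(k)|)\qquad(k\in\mathbb Z).$$
*Hence no solution is bounded, and the periodic, antiperiodic, Dirichlet and Neumann problems on $[0,1]$ have no solution.*

Scalar superlinear Dirichlet problems on an interval have infinitely many solutions; see, for example, [St]. Rabinowitz and Struwe asked whether the same holds for scalar elliptic equations without symmetry, and a positive answer is announced in [LL]. That question is usually posed with a potential that is $o(|q|^2)$ at the origin. For gradient systems, this extra hypothesis does not restore large solutions.

**Corollary B′.** *For $n\ge2$ there is a smooth potential $\tilde V\ge0$, vanishing near $q=0$ and equal to $V$ for $|q|\ge1$, for which the solutions of each of these four boundary value problems form a bounded set in $C^1([0,1])$.*

The next theorem shows that both the quadratic growth and the constant $\pi/2$ in Theorem A are optimal.

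**Theorem C.** *Let $n\ge1$, and let $H=F+K$ be smooth, $1$-periodic and satisfy (AR). Suppose that no solution of (HS) blows up, and that*
$$a(t)|z|^2-C_0\le K(t,z)\le b(t)|z|^2+C_0$$
*for continuous $1$-periodic functions $a,b$ with $\int_0^1(b-a)<\pi$. Then (HS) has an unbounded sequence of $1$-periodic solutions.*

Thus, for $n\geq 2$ and systems with (AR), global solutions and $|K|\le b(t)\langle z\rangle^2$, there are infinitely many periodic solutions if $\int b<\pi/2$. For every larger threshold there may be none.

Finally we consider the plane. The theorem of [CG] gives a $1$-periodic solution under these assumptions:

- (A1), (A2): Carathéodory regularity, periodicity and uniqueness.
- (A3): every solution that meets the origin at a time in $[0,1]$ exists on $[0,1]$.
- (A4): every solution that starts at time $0$ and blows up in $(0,1]$ makes infinitely many clockwise turns.
- (A5): the number of turns on $[0,1]$, defined as $+\infty$ in case of blow-up, tends to $+\infty$ as $|z(0)|\to\infty$.
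- (A6): the clockwise angular velocity is bounded below for large $|z|$.

**Theorem D.** *Let $n=1$ and $\mu>2$. There is a smooth, bounded, $1$-periodic $K$, with $z\cdot\nabla K=o(|z|^\mu)$ uniformly in $t$, such that $H=F+K$ has no $k$-periodic solution for any integer $k\ge1$. The system satisfies (AR), (A1)–(A3), (A5) and (A6).*

So (A4) cannot be dropped from [CG], and the absence of blow-up cannot be dropped from Theorem C.

### Method and credit

The flow of $F$ rotates each sphere along its Hopf circles. Cant [Ca] showed that a strongly contracting source–sink contactomorphism of a sphere can have no translated points. Cant and Hedicke [CH] used a truncated height function to do this at the least cost allowed by a theorem of Shelukhin [Sh]. Lemma 3 below adapts their idea.

We add three ingredients. The first is a focusing inequality on all of $\mathbb R^{2n}$, which yields a Lyapunov function unaffected by the flow of $F$. The second is a logarithmically slow time profile, which preserves (AR). The third is a realization of focusing maps by convex potentials.

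Theorem C is a perturbation argument in the spirit of [BB1]. The idea of sending a closed set to infinity in Theorem D comes from symplectic excision [KT]. The proofs use none of these papers' results.

## 2. Two lemmas

The flow of $F$ is $\varphi^t(z)=e^{t\omega(z)J}z$, where $\omega(z)=2f'(|z|^2)$.

**Lemma 1.** *Let $G(t,\zeta)$ be smooth and $K(t,z)=G(t,\varphi^{-t}z)$. Then $z(t)=\varphi^t(\zeta(t))$ solves the system with Hamiltonian $F+K$ if and only if $\zeta$ solves the system with Hamiltonian $G$.*

*Proof.* We have $\dot z=J\nabla F(z)+D\varphi^t\,\dot\zeta$. Since $\varphi^t$ is symplectic, $D\varphi^t\,J\nabla G=J\nabla K$. ∎

Fix a unit vector $e$ and write $z^\perp=z-(z\cdot e)e$. Call a map $A:\mathbb R^{2n}\to\mathbb R^{2n}$ **$\eta$-focusing** along $e$ if
$$\langle z^\perp\rangle^2+\langle (Az)^\perp\rangle^2\le\eta\,\big(\langle z\rangle^2+\langle Az\rangle^2\big)\qquad\text{for all }z.$$

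**Lemma 2.** *Let $L_\pm$ be quadratic forms with $L_-(e)<0<L_+(e)$. There are $\eta,c>0$ such that every $\eta$-focusing map $A$ satisfies*
$$L_+(Az)-L_-(z)\ge c\langle z\rangle^2\qquad\text{for all }z.$$

*Proof.* Let $S=\langle z\rangle^2+\langle Az\rangle^2$ and $\lambda=\min\{L_+(e),-L_-(e)\}$. Focusing gives $(z\cdot e)^2+(Az\cdot e)^2\ge(1-\eta)S$. Also $|L_\pm(z)-(z\cdot e)^2L_\pm(e)|\le C|z||z^\perp|$. By Cauchy–Schwarz,
$$L_+(Az)-L_-(z)\ge\big(\lambda(1-\eta)-C\sqrt\eta\big)S.$$
Take $\eta$ small. ∎

We shall also use the following observation. If real numbers $L_k$, $k\in\mathbb Z$, satisfy
$$L_{k+1}-L_k\ge c(1+|L_k|),\tag{1}$$
then $|L_k|\to\infty$ exponentially as $k\to\pm\infty$. Indeed, for large $k$ we have $L_k>0$ and $L_{k+1}\ge(1+c)L_k$. For very negative $k$ we have $L_{k+1}<0$ and $|L_k|\ge(1+c)|L_{k+1}|$.

## 3. Proof of Theorem A

In this section $e$ is the unit vector in the $x_1$ direction.

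**Lemma 3.** *For $\varepsilon,\eta\in(0,1)$ there is a smooth autonomous Hamiltonian $G_1$, with $|G_1|\le(\frac\pi2+\varepsilon)\langle z\rangle^2$ and $|\nabla G_1|\le C\langle z\rangle$, whose time-one map is $\eta$-focusing.*

*Proof.* For small $\sigma>0$, choose a smooth, odd, nondecreasing function $g$ such that $g(u)=u/\sigma$ on $[0,\sigma]$, $g$ is constant on $[2\sigma,\infty)$, and $|g|\le1+\sigma$. Put
$$r=\langle z\rangle,\qquad u=y_1/r,\qquad v=x_1/r,\qquad G_0=\tfrac12r^2g(u).$$
Let $T=\pi+\varepsilon$ and $G_1=TG_0$. The bounds on $G_1$ hold for small $\sigma$. It remains to study the flow of $G_0$ on $[0,T]$.

This flow is given by $\dot z=(g-\frac12ug')Jz+\frac12rg'e$. Therefore
$$\dot u=-vg,\qquad \dot v=ug+\tfrac12g'\,(1-u^2-v^2),\qquad \frac{d}{dt}\log r=\tfrac12vg'.\tag{2}$$
Since $u^2+v^2<1$, the function $v$ is nondecreasing.

Along an orbit, either $u\equiv0$ or $u$ never vanishes. In the second case (2) gives
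$$\frac d{dt}\arctan\frac v{|u|}=|g|+\frac{|u|\,g'\,(1-u^2-v^2)}{2(u^2+v^2)}\ge|g|.$$
As $|g(u)|\ge1$ for $|u|\ge\sigma$, an orbit spends time at most $\pi$ in $\{|u|\ge\sigma\}$. So every orbit satisfies
$$\int_0^T\tfrac12g'\,dt\ge\frac\varepsilon{2\sigma}.\tag{3}$$

Put $\gamma=\eta/2$ and assume $4\sigma^2\le\gamma/2$. Note that $\langle z^\perp\rangle^2=r^2(1-v^2)$. If $1-v^2\le\gamma$ at both $t=0$ and $t=T$, the focusing inequality holds.

Suppose $1-v(0)^2>\gamma$. The times at which $1-v^2>\gamma$ form an initial interval $I$. On $I$ we have $\dot v\ge\frac\gamma2\cdot\frac12g'$, so $\int_I\frac12g'\le4/\gamma$. By (3), $T\notin I$ when $\sigma$ is small. After $I$ we have $v\ge\sqrt{1-\gamma}\ge\frac12$. Hence
$$\log\frac{r(T)}{r(0)}\ge-\frac4\gamma+\frac12\Big(\frac\varepsilon{2\sigma}-\frac4\gamma\Big).$$
For small $\sigma$, independent of the orbit, this gives $r(0)^2\le\gamma r(T)^2$. Therefore
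$$\langle z(0)^\perp\rangle^2+\langle z(T)^\perp\rangle^2\le r(0)^2+\gamma r(T)^2\le\eta\,r(T)^2.$$
The case $1-v(T)^2>\gamma$ follows from the symmetry $(t,v)\mapsto(T-t,-v)$ of (2). ∎

*Proof of Theorem A.* We may assume $\varepsilon<1$. It suffices to obtain $\int b<\frac\pi2+2\varepsilon$.

**The Lyapunov function.** The time-one map $U$ of $G_2=\varepsilon(x_1y_2-x_2y_1)$ rotates the $(x_1,x_2)$-plane and the $(y_1,y_2)$-plane by the angle $\varepsilon$. Set
$$L(z)=x_1x_2+y_1y_2-\tfrac12\sin\varepsilon\cos\varepsilon\,|z|^2.$$
Then $L(e)<0<L(Ue)$. Moreover, $L$ is invariant under every $e^{\theta J}$, and hence under $\varphi^t$.

Apply Lemma 2 with $L_-=L$ and $L_+=L\circ U$, and then Lemma 3. We obtain $G_1$ whose time-one map $A$ satisfies
$$L(UAz)-L(z)\ge c\langle z\rangle^2.\tag{4}$$

**The Hamiltonian.** Let $\varepsilon'>0$. Since $\int_0 dt/t$ diverges, there are nonnegative $\beta_1,\beta_2\in C_c^\infty((0,1))$ with
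$$\int\beta_j=1,\qquad t\beta_j(t)\le\varepsilon',$$
and with the support of $\beta_1$ to the left of that of $\beta_2$. Define
$$K(t,z)=\beta_1(t)\,G_1(\varphi^{-t}z)+\beta_2(t)\,G_2(\varphi^{-t}z),\qquad0\le t\le1,$$
and extend it periodically. The extension is smooth.

The bound on $|K|$ holds with $b=(\frac\pi2+\varepsilon)\beta_1+\frac\varepsilon2\beta_2$. Next,
$$\|D\varphi^{-t}(z)\|\le1+Ct\langle z\rangle^{\mu-2},\qquad|\partial_t\varphi^{-t}(z)|\le C\langle z\rangle^{\mu-1}.$$
These give $|\partial_tK|\le C\langle z\rangle^\mu$ and
$$|\nabla K|\le C(\varepsilon')\langle z\rangle+C_1\varepsilon'\langle z\rangle^{\mu-1},$$
where $C_1$ does not depend on $\varepsilon'$. For small $\varepsilon'$ we get the required gradient bound.

**The dynamics.** By Lemma 1 and the linear growth of $\nabla G_j$, all solutions are global, and $\langle z\rangle$ changes by a bounded factor during one period. The period map is $P=\varphi^1\circ U\circ A$. By (4),
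$$L(Pz)-L(z)\ge c\langle z\rangle^2\ge c'(1+|L(z)|).$$
Thus $L_k=L(z(k))$ satisfies (1), and the theorem follows. ∎

## 4. Proof of Theorem B

Write $z=(q,p)$, $q=(q_1,q')$ and $p=(p_1,p')$. Let $\Lambda(z)=q_1p_2-q_2p_1$. This form is invariant under the harmonic oscillator flow $e^{\tau J}$.

### Step 1. Increasing the angular momentum by kicks

Let $\mathcal W$ be the class of smooth functions $W(q)$ such that $|D^kW|\le C\langle q\rangle^{2-k}$ for $k=0,1,2$ and $q\cdot\nabla W-2W$ is bounded. Put $\kappa_W(q,p)=(q,p-\nabla W(q))$. A **kick** is a map $e^{-\tau J}\circ\kappa_W\circ e^{\tau J}$ with $W\in\mathcal W$ and $\tau\in\mathbb R$. Kicks are globally Lipschitz.

Quadratic forms $W$, with $\tau=0$ or $\pi/2$, give all lower and upper symmetric shears. These generate $\mathrm{Sp}(2n,\mathbb R)$. So every linear symplectic map is a finite composition of kicks.

**Lemma 4.** *Some finite composition $B$ of kicks satisfies $\Lambda(Bz)-\Lambda(z)\ge c\langle z\rangle^2$ for all $z$.*

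*Proof.* Let $e$ be the unit vector in the $p_1$ direction. For $M\ge1$ take
$$W(q)=-Mq_1\sqrt{1+M^2q_1^2+|q'|^2}\in\mathcal W.$$
Differentiation shows that $\kappa_W$ increases $p_1$ by at least $M\langle q\rangle$ and changes $p'$ by at most $|q'|$.

Let $S$ be the linear symplectic map that fixes $(q_1,p_1)$ and sends $(q',p')$ to $(p',-q')$. Put $A=\kappa_W\circ S\circ\kappa_W$. Given $z$, let $\hat p$ be the $p'$-component of $\kappa_W(z)$, and set $D=\langle q\rangle+|\hat p|$.

The two applications of $\kappa_W$ increase $p_1$ by at least $MD$ in total. Hence $\langle z\rangle^2+\langle Az\rangle^2\ge M^2D^2/2$.

The $p'$-components of $z$ and $Az$ have norm at most $D$, and their position components are $q$ and $(q_1,\hat p)$. Hence $\langle z^\perp\rangle\le2D$ and $\langle(Az)^\perp\rangle\le2D$. So $A$ is $16/M^2$-focusing.

The symplectic group acts transitively on nonzero vectors, so we can choose linear symplectic maps $S_\pm$ with $\Lambda(S_-e)<0<\Lambda(S_+e)$. For large $M$, Lemma 2 with $L_\pm=\Lambda\circ S_\pm$ shows that $B=S_+AS_-^{-1}$ works. ∎

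### Step 2. Spreading the kicks over many oscillations

**Lemma 5.** *There are $\tau_*>1$, $c_0>0$ and a finite sum $w(\tau,q)=\sum_j a_j(\tau)W_j(q)$, with $a_j\in C_c^\infty((1,\tau_*))$ and $W_j\in\mathcal W$, such that*
$$|w|+|\tau\partial_\tau w|\le\tfrac16\langle q\rangle^2,\qquad\|D_q^2w\|\le\tfrac16,\tag{5}$$
*and every solution $Z=(Q,Q_\tau)$ of*
$$Q_{\tau\tau}+Q+\nabla w(\tau,Q)=0\tag{6}$$
*satisfies $\Lambda(Z(\tau_*))-\Lambda(Z(0))\ge c_0\langle Z(0)\rangle^2$.*

*Proof.* Write $B=B_N\circ\dots\circ B_1$, where $B_j=e^{-\tau_jJ}\kappa_{W_j}e^{\tau_jJ}$ and $0\le\tau_j<2\pi$. Take $a_j\ge0$ with integral $1$, supported within distance $\sigma$ of $\tau_j+2\pi\mathbb Z$. Require the supports to lie in successive disjoint intervals.

On the $j$-th interval, $\zeta=e^{-\tau J}Z$ satisfies $\zeta_\tau=a_j(\tau)X_j(\tau,\zeta)$, where
$$X_j(\tau,\zeta)=e^{-\tau J}\big(0,-\nabla W_j(\mathrm{pr}_q\,e^{\tau J}\zeta)\big).$$
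This field is $2\pi$-periodic in $\tau$ and uniformly Lipschitz in $\zeta$, and $|X_j|+|\partial_\tau X_j|\le C\langle\zeta\rangle$. The time-one map of the frozen field $X_j(\tau_j,\cdot)$ is $B_j$.

By Gronwall's inequality, the evolution across the $j$-th interval differs from $B_j$ by at most $C\sigma\langle\zeta\rangle$. Here $C$ is independent of $\sigma$ and $a_j$. Composing these estimates gives
$$|\zeta(\tau_*)-B\zeta(0)|\le C\sigma\langle\zeta(0)\rangle$$
for any $\tau_*$ beyond all the supports. Since $\Lambda$ is quadratic and $\Lambda(\zeta)=\Lambda(Z)$, Lemma 4 gives the asserted inequality for small $\sigma$. Fix such a $\sigma<1$.

It remains to arrange (5). Choose $\psi\in C_c^\infty((-\sigma,\sigma))$ with $\psi\ge0$ and $\int\psi=1$. Successively for $j=1,\dots,N$, take
$$a_j(\tau)=\Big(\sum_{i=I_j}^{I_j'}\frac1i\Big)^{-1}\sum_{i=I_j}^{I_j'}\frac{\psi(\tau-\tau_j-2\pi i)}{i},$$
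with $I_j$ large enough to place the support after the previous ones. The harmonic series diverges, so $\sup(|a_j|+|\tau a_j'|)\to0$ as $I_j'\to\infty$. This gives (5). ∎

### Step 3. The potential

Fix $w$ as in Lemma 5 and put $U(\tau,q)=\frac12\langle q\rangle^2+w(\tau,q)$. For small $\delta\in(0,1)$ define
$$\mu=2+2\delta,\qquad\lambda(q)=2\tau_*\langle q\rangle^\delta,\qquad V(t,q)=\lambda(q)^2\,U\big(t\lambda(q),q\big)\quad(0\le t\le1).$$
The term $w(t\lambda(q),q)$ vanishes for $t\le1/\lambda(q)$ and for $t\ge\frac12$. So $V$ extends to a smooth $1$-periodic function. By (5), $\frac13\langle q\rangle^2\le U\le\frac23\langle q\rangle^2$, which gives the bounds on $V$.

**Convexity.** For $k=1,2$ we have $|D^k\log\lambda|\le C\delta\langle q\rangle^{-k}$. For $i,k\le2$ we have $|(\tau\partial_\tau)^iD_q^kU|\le C\langle q\rangle^{2-k}$. Hence, uniformly in $(t,q)$,
$$D_q^2V=\lambda^2\big(I+D_q^2w+O(\delta)\big).$$
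With (5), this gives the Hessian bounds for small $\delta$.

**Superquadraticity.** By the definition of $\mathcal W$, $q\cdot\nabla U=2U+O(1)$. By (5), $|\tau U_\tau|\le U/2$. Therefore, for large $|q|$,
$$q\cdot\nabla V=\lambda^2\Big[q\cdot\nabla U+\delta\frac{|q|^2}{\langle q\rangle^2}(2U+\tau U_\tau)\Big]\ge(2+\delta)V.$$

**Global existence.** On $(0,1]$, the energy $E=\frac12|\dot q|^2+V$ satisfies
$$|\dot E|=|\partial_tV|=\lambda^2|\tau w_\tau|/t\le E/t.$$
This excludes blow-up, in either time direction, at any time in $(0,1]$. As $t\downarrow0$ it gives $\langle q\rangle^\mu\le C/t$, so $t\lambda(q(t))\le Ct^{1-\delta/\mu}\to0$. Thus for small $t$ the solution lies where $w$ vanishes, and $E$ is constant. The solution therefore extends to $t=0$. By periodicity, all solutions are global.

### Step 4. The gain of angular momentum

In this step all constants are independent of $\delta$ and of the solution.

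Given a solution $q$, let $R\ge1$ be the unique number such that
$$R^2=\langle q(0)\rangle^2+|\dot q(0)|^2/\Omega^2,\qquad\text{where }\Omega=2\tau_*R^\delta.$$
It exists because the left side increases to infinity with $R$, while the right side is nonincreasing and at least $1$.

Put $Q(\tau)=q(\tau/\Omega)$ and $Z=(Q,Q_\tau)$. Then $\langle Z(0)\rangle=R$, and for $0\le\tau\le\Omega$,
$$Q_{\tau\tau}=-\nabla_Q\big[m^2U(\tau m,Q)\big],\qquad m=m(Q)=(\langle Q\rangle/R)^\delta.\tag{7}$$

**The interval $[0,\tau_*]$.** Let $Z_0$ solve (6) with $Z_0(0)=Z(0)$. Choose $C_2\ge2$, depending only on $w$, so that $\langle Z_0\rangle\le(C_2-1)R$ on $[0,\tau_*]$.

We have $|\nabla m|\le\delta m/\langle Q\rangle$. So, as long as $\langle Q\rangle\le C_2R$, the forces in (6) and (7) differ at $Q$ by at most
$$C\langle Q\rangle(|m-1|+\delta)\le C\delta R.$$
Here we used $s|s^\delta-1|\le C\delta$ for $0<s\le C_2$. The vector field of (6) is globally Lipschitz, so Gronwall's inequality gives
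$$|Z-Z_0|\le C\delta R.\tag{8}$$
If $C\delta\le\frac12$, this keeps $\langle Q\rangle$ below $C_2R$, so (8) holds on all of $[0,\tau_*]$. By Lemma 5,
$$\Lambda(Z(\tau_*))-\Lambda(Z(0))\ge(c_0-C\delta)R^2.$$

**The interval $[\tau_*,\Omega]$.** Radial forces exert no torque, and $m$ is radial. Hence
$$\frac d{d\tau}\Lambda(Z)=-m^2\,(Q_1\partial_2w-Q_2\partial_1w)(\tau m,Q).$$
This vanishes unless $m\le\tau_*/\tau\le1$, in which case $\langle Q\rangle\le R(\tau_*/\tau)^{1/\delta}$. Therefore
$$|\Lambda(Z(\Omega))-\Lambda(Z(\tau_*))|\le CR^2\int_{\tau_*}^\infty(\tau_*/\tau)^{2/\delta}\,d\tau\le C\delta R^2.\tag{9}$$

**Conclusion.** The angular momentum of $q$ is $\Omega\Lambda(Z)$. For small $\delta$, it therefore increases over $[0,1]$ by at least $\frac12c_0\Omega R^2$. Its initial absolute value is at most $\Omega R^2$, and $\Omega R^2\ge1$. This proves the inequality in Theorem B.

If $q$ were bounded, then $\ddot q$ and hence $\dot q$ would be bounded, contradicting the growth of $\Lambda$. Each of the four boundary conditions would force $\Lambda(1)=\Lambda(0)$. ∎

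*Proof of Corollary B′.* Take $\tilde V=\chi(|q|)V$, where $0\le\chi\le1$, $\chi=0$ near $0$, and $\chi=1$ on $[1,\infty)$. The proof of global existence is unchanged.

The additional force is bounded and supported in $\{|q|\le1\}$. In (7) it has size $O(\Omega^{-2})$. For large $R$ it therefore adds only $O(1)$ to the right sides of (8) and (9). So the angular momentum still increases strictly when $R$ is large.

Consequently, solutions of the boundary value problems have bounded initial data. Global existence and continuous dependence give the $C^1$ bound. ∎

## 5. Proof of Theorem C

### Reductions

We may assume that $a$ and $b$ are smooth. Necessarily $b\ge a$. Condition (AR) and the lower bound on $K$ give
$$H\ge c|z|^\mu-C,\qquad\tfrac12z\cdot\nabla H-H\ge c|z|^\mu-C.\tag{10}$$
We use (AR) only through (10).

Let $\bar a=\int_0^1a$ and $\gamma'=2(a-\bar a)$. The periodic substitution $z=e^{\gamma(t)J}\zeta$ replaces $H$ by $H(t,e^{\gamma J}\zeta)-(a-\bar a)|\zeta|^2$. It preserves (10) and the function $d=b-a$. So we may assume that $a$ is constant.

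Put $h(s)=f(s)+as-C_0$ and $\bar d=\int_0^1d<\pi$. Then
$$H_-:=h(|z|^2)\le H\le H_+:=h(|z|^2)+d(t)|z|^2+2C_0.$$

Let $\chi_R$ be a smooth, radially nonincreasing, compactly supported cutoff equal to $1$ on $\{|z|\le R\}$. Set
$$H_R=\chi_RH+(1-\chi_R)H_+.$$
Then $H_-\le H_R\le H_+$. Since $(z\cdot\nabla\chi_R)(H-H_+)\ge0$, the function $H_R$ satisfies (10) with constants independent of $R$.

### A deformation lemma

Let $E_N$ be the space of loops $z=\sum_{|j|\le N}e^{2\pi jtJ}z_j$ with $z_j\in\mathbb R^{2n}$. The action of a loop is
$$\Phi_H(z)=\int_0^1\big(\tfrac12\dot z\cdot Jz-H\big)dt=\pi\sum_j j|z_j|^2-\int_0^1H\,dt.$$
At a periodic solution, and at a critical point of $\Phi_H|_{E_N}$, we have
$$\Phi_H(z)=\int_0^1\big(\tfrac12z\cdot\nabla H-H\big)dt.\tag{11}$$

**Lemma 6.** *Let $H^\sigma$, $0\le\sigma\le1$, be a smooth family of $1$-periodic Hamiltonians satisfying (10) and $|\nabla H^\sigma|\le C\langle z\rangle^{\mu-1}$ uniformly. Suppose that no $H^\sigma$ has a $1$-periodic solution of action $\alpha$. Then, for all large $N$, an isotopy of $E_N$ carries $\{\Phi_{H^0}\ge\alpha\}$ onto $\{\Phi_{H^\sigma}\ge\alpha\}$ at time $\sigma$.*

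*Proof.* We first show that, for large $N$, $\alpha$ is a regular value of every $\Phi_{H^\sigma}|_{E_N}$. Otherwise there are critical points $z^{(N)}$ at level $\alpha$, with $N\to\infty$ and $\sigma_N\to\sigma$.

By (10) and (11) they are bounded in $L^\mu$. So $\nabla H^{\sigma_N}(t,z^{(N)})$ is bounded in $L^{\mu/(\mu-1)}$. With $P_N$ the $L^2$ projection onto $E_N$, they satisfy
$$-J\dot z^{(N)}=P_N\nabla H^{\sigma_N}(t,z^{(N)}).$$
Test this equation against $\sum_j\operatorname{sgn}(j)e^{2\pi jtJ}z_j^{(N)}$ and use the embedding $H^{1/2}\subset L^\mu$. This bounds $z^{(N)}$ in $H^{1/2}$, hence in every $L^p$ with $p<\infty$. The equation then bounds $z^{(N)}$ in $H^1$. A subsequence converges uniformly to a periodic solution, which has action $\alpha$ by (11). This is a contradiction.

Now fix a large $N$ and write $\Phi=\Phi_{H^\sigma}|_{E_N}$. By (10), the superlevel sets lie in a common ball. The isotopy is the flow of $-(\partial_\sigma\Phi)\nabla\Phi/|\nabla\Phi|^2$, cut off outside a neighbourhood of $\{\Phi=\alpha\}$. ∎

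### Gaps in the action spectrum

For a function $g$ on $[0,\infty)$, let $g^*(\lambda)=\sup_{s\ge0}(\lambda s-g(s))$. This is nondecreasing in $\lambda$. Set
$$\alpha_k=h^*(\pi k)+1,\qquad\ell_k(s)=\pi ks-h^*(\pi k)\le h(s).$$
For large $\lambda$, $h^*(\lambda)=c(\lambda-a)^{\mu/(\mu-2)}+C_0$, and the derivative of this function tends to infinity. Since $\bar d<\pi$, all large $k$ satisfy
$$\alpha_k<h^*\big(\pi(k+1)-\bar d\big)-2C_0.\tag{12}$$
Fix such a $k$ and consider two families of Hamiltonians:

1. $h_\sigma(|z|^2)$, where $h_\sigma=(1-\sigma)\ell_k+\sigma h$ and $0<\sigma\le1$;
2. $(1-\sigma)H_-+\sigma H_+$, where $0\le\sigma\le1$.

*Neither family has a $1$-periodic solution of action $\alpha_k$.* Both families are radial, so $s=|z|^2$ is constant along solutions. The zero solution has action at most $h^*(\pi k)<\alpha_k$.

In family 1, a nonzero periodic solution has $h_\sigma'(s)=\pi j$ for an integer $j$. By (11) its action is $h_\sigma^*(\pi j)$. Since $\ell_k\le h_\sigma\le h$, this is at most $h^*(\pi k)$ if $j\le k$, and at least $h^*(\pi(k+1))>\alpha_k$ if $j>k$.

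In family 2, the condition is $h'(s)+\sigma\bar d=\pi j$, and the action is $h^*(\pi j-\sigma\bar d)-2\sigma C_0$. This is less than $\alpha_k$ if $j\le k$. By (12), it is greater than $\alpha_k$ if $j>k$.

### Linking

**Claim.** *For every $R$, the Hamiltonian $H_R$ has a $1$-periodic solution with action in $[\alpha_k,\alpha_{k+1}]$.*

Suppose not. Let $Y_k\subset E_N$ be spanned by the modes $j\le k$. Every Hamiltonian $G\ge\ell_k(|z|^2)$ satisfies
$$\Phi_G\le h^*(\pi k)<\alpha_k\quad\text{on }Y_k.\tag{13}$$
Consider the sphere
$$\Sigma=\Big\{z\in Y_k^\perp:\ \pi\sum_{j>k}(j-k)|z_j|^2=2\Big\}.$$
On $\Sigma$, the action for family 1 equals $\alpha_k+1-\sigma\int_0^1(h-\ell_k)(|z|^2)\,dt$. The set $\Sigma$ is bounded in $H^{1/2}$, and hence in $L^\mu$, uniformly in $N$. So this action is at least $\alpha_k$ for some $\sigma=\sigma_0>0$ independent of $N$.

For large $N$, we deform $\Sigma$ by applying Lemma 6 three times at level $\alpha_k$.

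- Family 1, for $\sigma_0\le\sigma\le1$, moves it into $\{\Phi_{H_-}\ge\alpha_k\}$.
- Family 2 moves it into $\{\Phi_{H_+}\ge\alpha_k\}\subset\{\Phi_{H_R}\ge\alpha_k\}$.
- The family $H_R+\sigma(\alpha_{k+1}-\alpha_k)$, which is admissible by our supposition, moves it into $\{\Phi_{H_R}\ge\alpha_{k+1}\}$.

By (13), the whole homotopy avoids $Y_k$. By (13) with $k+1$ in place of $k$, its final map avoids $Y_{k+1}$.

Project the homotopy orthogonally to $Y_k^\perp\setminus\{0\}$ and then radially to $\Sigma$. This deforms the identity of $\Sigma$ into a map that misses the nonempty set $\Sigma\cap Y_{k+1}$. Such a map has degree $0$, a contradiction. The claim is proved.

### Removing the cutoff

By (10) and (11), the solution given by the claim meets a ball $\{|z|\le M_k\}$, where $M_k$ is independent of $R$.

No solution of (HS) blows up. By continuous dependence, all solutions of (HS) that meet this ball during $[0,1]$ remain in some ball $\{|z|\le M_k'\}$ during $[0,1]$. For $R>M_k'$, uniqueness shows that our solution for $H_R$ solves (HS).

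Finally $\alpha_k\to\infty$, so by (11) these solutions form an unbounded sequence. ∎

## 6. Proof of Theorem D

Use the coordinates $z=\sqrt{2\rho}\,(\cos\theta,-\sin\theta)$, in which $\dot\theta=H_\rho$ and $\dot\rho=-H_\theta$.

Changes to $F$ on a compact set can be absorbed into $K$. We may therefore assume that $\omega(\rho)=dF/d\rho$ equals $1$ on $[0,\frac14]$ and is strictly increasing afterwards. The periodic points of $\varphi^1$ are then the origin and the circles with $\rho>\frac14$ on which $\omega/2\pi$ is rational.

We shall make every one of these orbits blow up, while the period map remains equal to $\varphi^1$ wherever it is defined.

### Step 1. Sending a comb to infinity

A **comb** of base $r>0$ and width at most $\eta\le3\pi/4$ is a set
$$\{(\theta,\rho):\ \rho\ge r,\ |\theta|\le l(\rho)\},$$
where $0\le l\le\eta$ and, for each $\varepsilon>0$, the set $\{l>\varepsilon\}$ has finitely many points in every bounded interval.

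**Lemma 7.** *Let $Z$ be a comb of base $r\ge\frac18$ and width at most $\eta$. There are two smooth autonomous Hamiltonians whose time-one maps, applied in succession, take $Z$ to a comb of base $r+1$ and width at most $\eta/2$. Each of these Hamiltonians $\Gamma$ vanishes for $\rho\le r/2$ and satisfies*
$$|\Gamma|+|\Gamma_\rho|\le C\eta,\qquad|\Gamma_\theta|\le C,$$
*with an absolute constant $C$.*

*Proof.* Fix $s\in C_c^\infty((-\frac43,\frac43))$ with $s(u)=u$ on $[-1,1]$. Regard $s_\eta(\theta)=\eta s(\theta/\eta)$ as a function on the circle.

The set $\{l>\eta/8\}$ is locally finite. Using disjoint bumps, choose a smooth $k(\rho)$ with $|k|,|k'|\le1$ such that $k=0$ and $k'=1$ at every point of this set. Arrange also that $k(r)=0$ and that $k$ vanishes for $\rho\le r/2$.

The first Hamiltonian is $-s_\eta(\theta)k(\rho)$. For $|\theta|\le\eta$ its equations are
$$\dot\theta=-\theta k'(\rho),\qquad\dot\rho=k(\rho).$$
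An arc of the comb with $l>\eta/8$ stays at its radius and contracts by the factor $\exp(-1)<\frac12$. Every other arc remains a circular arc, with half-length at most $\exp(1)\,\eta/8<\eta/2$ throughout the motion. The radii move by a diffeomorphism of $[r,\infty)$. So the image is a comb of base $r$ and width at most $\eta/2$.

The second Hamiltonian is $-s_\eta(\theta)v(\rho)$, where $0\le v\le1$, $v=0$ for $\rho\le r/2$, $v=1$ for $\rho\ge r$, and $|v'|\le C$. It translates the comb by $1$ in $\rho$. ∎

Let $Z$ be the comb of base $\frac18$ defined as follows. If $\omega(\rho)/2\pi=p/q$ in lowest terms, put $l(\rho)=\min\{\pi/q,\,3\pi/4\}$. Otherwise put $l(\rho)=0$. Set
$$Z_0=\{0\}\cup\big(Z\cap\{\rho\ge\tfrac14\}\big).$$

We construct a Hamiltonian $G(t,\cdot)$ for $-\frac18\le t<0$. Each move below is run with a smooth time profile supported in the interior of its time interval.

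During $[-\frac18,-\frac1{16}]$, move the origin to the point $(\theta,\rho)=(0,\frac18)$. Use a Hamiltonian supported in a thin neighbourhood of the segment joining these two points. This maps $Z_0$ into $Z$.

Next, for $j\ge0$, put
$$t_j=-2^{-j}/16,\qquad r_j=j+\tfrac18,\qquad\eta_j=2^{-j}\cdot\tfrac{3\pi}4.$$
During $[t_j,t_{j+1}]$, apply Lemma 7 to the current image of $Z$, which has base $r_j$ and width at most $\eta_j$. The time profiles can be taken bounded by $C2^j$. Hence, on $[t_0,0)$,
$$|G|+|G_\rho|+|tG_\theta|\le C.\tag{14}$$

Stage $j$ is supported in $\{\rho\ge r_j/2\}$, and $r_j\to\infty$. So the rules $G(0,\cdot)=0$ and $G(-t,\cdot)=-G(t,\cdot)$, with $G=0$ for $|t|\ge\frac18$, define a smooth bounded function on $\mathbb R\times\mathbb R^2$. Its Hamiltonian system has two properties.

- **(a)** A solution that lies in $Z_0$ at time $-\frac18$ cannot be continued to time $0$, because $\rho(t_j)\ge r_j$.
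- **(b)** A solution defined on $[-\frac18,\frac18]$ is even in $t$, by uniqueness and the oddness of $G$. In particular, it returns to its starting point.

### Step 2. The Hamiltonian

For $-\frac14\le t\le\frac34$ define
$$K(t,z)=G\big(t,\varphi^{-t}z\big)+G\big(t-\tfrac12,\ e^{-\pi J/2}\varphi^{-(t-1/2)}z\big),$$
and extend it periodically. Then $K$ is smooth and bounded.

The first term is $G(t,\theta-t\omega(\rho),\rho)$, with $\rho$-derivative $G_\rho-t\omega'G_\theta$. The second term is analogous. By (14),
$$z\cdot\nabla K=2\rho K_\rho=O(\rho+\rho^{\mu/2-1})=o(|z|^\mu).$$
Hence $H=F+K$ satisfies (AR).

Let $z$ be a solution defined on $\mathbb R$. By Lemma 1 and (b), there is a single point $\zeta$ such that $z(t)=\varphi^t\zeta$ whenever $\operatorname{dist}(t,\frac12\mathbb Z)\ge\frac18$. By (a),
$$\varphi^j\zeta\notin Z_0\quad\text{and}\quad\varphi^{j+1/2}\zeta\notin e^{\pi J/2}Z_0\qquad\text{for all }j\in\mathbb Z.\tag{15}$$

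Suppose that $z$ has an integer period. By (15), $\zeta\ne0$. So $\zeta$ lies on a circle with $\rho>\frac14$ and $\omega/2\pi=p/q$ in lowest terms.

If $q\ge2$, one of the equally spaced points $\varphi^j\zeta$ has $|\theta|\le\pi/q$. This contradicts (15).

If $q=1$, then (15) forces the angle of $\zeta$ to lie within $\pi/4$ of $\pi$. The angle of $\varphi^{1/2}\zeta$ then lies within $\pi/4$ of $0$ or $\pi$, hence within $3\pi/4$ of $\pi/2$. This again contradicts (15).

So there is no solution of integer period.

### Step 3. The hypotheses of Cagnetta and Gidoni

Use $[-\frac14,\frac34]$ as the period interval; a time shift turns it into $[0,1]$. Conditions (A1) and (A2) follow from smoothness, and (A6) follows from (AR).

For (A5), consider a solution that exists on the whole period interval and has large initial value $\rho_0$ of $\rho$. Each stage changes $\rho$ by at most $C$, and the stages $j\ge N$ vanish on $\{\rho\le r_N/2\}$. Together with (b), this gives
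$$\min\rho\ge\min\{\rho_0-CN,\ r_N/2\}\qquad\text{for every }N.$$
So $\min\rho\to\infty$ as $\rho_0\to\infty$. By (b), the solution makes exactly $\omega(\rho_0)/2\pi$ turns, and this tends to infinity.

For (A3), note that $K$ vanishes at all times near the arc $\{\rho=\frac1{32},\ |\theta-\pi|\le1\}$. Let $z_*$ be its midpoint. Since $\omega=1$ there, a solution through $z_*$ remains on this arc for one unit of time in each direction.

Choose a compactly supported area-preserving diffeomorphism $\psi$ with $\psi(0)=z_*$, and replace $H(t,z)$ by $H(t,\psi(z))$. The new system satisfies (A3). It is conjugate to the old one and agrees with it outside a compact set, so all the other properties persist. ∎

## 7. Remaining questions

Our methods do not decide whether Theorem B holds for every $\mu>2$, or what happens at the endpoint $\int(b-a)=\pi$ in Theorem C. Our examples are not of the additive form $H_0(z)+p(t)\cdot z$, so they do not address the growth restrictions for that class.
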